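\documentclass[12pt]{iopart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cov}{\mathop{\rm Cov}\nolimits}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Nearest Lee-Yang zeros and a proof of the Griffiths singularity in the $\pm J$ spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rigorously the zeros of the partition function of the symmetric $\pm J$ Ising spin glass near the origin of the complex field plane. In every dimension $d\ge2$ and at every temperature below the critical point $T_c$ of the pure ferromagnet, a large sample has a zero on the imaginary axis within distance $\theta$ of the origin with probability at least $\exp[-(A+o(1))/\theta]$, where $A$ is explicit. The exponent $2.2$ of $1/\theta$ found numerically therefore cannot be asymptotic. In an interval of temperatures below $T_c$ we show that the exponent is exactly $1$. In two dimensions we show in addition that zeros off the imaginary axis are exponentially rarer than zeros on it. It follows that, in this interval, the quenched free energy of the infinite square lattice is infinitely differentiable but not analytic at zero field. In all dimensions $d\ge2$ we prove the same for the sample-to-sample covariance of the magnetization.
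\end{abstract}

\section{Introduction}

The dependence of the free energy on the field $h$ is governed by the zeros of the partition function in the plane of $z=2\beta h$ \cite{LY}. The circle theorem confines these zeros to the imaginary axis for a ferromagnet, whereas in a spin glass they spread over the plane \cite{Ozeki,MNH}. We ask how they approach the origin in the $\pm J$ model and whether they produce a singularity there.

For the diluted ferromagnet, Griffiths \cite{Griffiths} showed that rare large clusters make the free energy non-analytic at $h=0$ below the critical temperature $T_c$ of the pure system, even in the absence of order. The density of zeros at $z=i\theta$ behaves as $\exp(-{\rm const}/\theta)$ \cite{Bray}. The argument of Griffiths uses two facts. Missing bonds isolate the clusters, and the contributions of different zeros cannot cancel because all of them lie on one line. Neither fact is available in the $\pm J$ model.

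In spin glasses, rare unfrustrated regions are known to slow down the dynamics \cite{Randeria,Dhar}. Rigorous work in equilibrium has established regularity: infinite differentiability at high temperature \cite{DKP}, and absence of order and uniqueness of the Gibbs state somewhat below $T_c$ \cite{Campanino,DeSantis}. The evidence for a singularity is numerical. Matsuda, Nishimori and Hukushima \cite{MNH} sampled the nearest zero on the imaginary axis for square lattices up to $12\times12$ at $T=0.5$, and proposed the density $\exp(-{\rm const}/\theta^\Delta)$ with $\Delta=2.2(1)$. A later study of the Bethe lattice detected no such tail above the spin glass phase \cite{Bethe}. We know of no proof of an equilibrium Griffiths singularity in this model.

In the present paper we show that $\Delta>1$ is impossible at any $T<T_c$ (Theorem 1), and that $\Delta=1$ in an interval $T_1<T<T_c$ (Theorem 2). Our main result, Theorem 3, is that in such an interval the quenched free energy in two dimensions is smooth but not analytic at $h=0$. We determine the sign and the factorial growth of its Taylor coefficients. Two observations replace the facts used by Griffiths. First, a missing bond is the average of a positive and a negative bond. Second, a zero off the imaginary axis requires twice as large a magnetic moment as a zero on the axis at the same distance, so such zeros are too rare to cause a cancellation.

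Section 2 sets up a cluster representation, and section 3 estimates the size and moment of the rare regions. The zeros are located in section 4 and the thermodynamic limit is treated in section 5. Section 6 is the conclusion. A property of the pure system is proved in the Appendix.

\section{Cluster representation of the partition function}

The Hamiltonian on the periodic hypercubic lattice $\Lambda$ with $N=L^d$ sites, $d\ge2$, is
\begin{equation}
\mathcal H=-\sum_{\langle x,y\rangle}J_{xy}\sigma_x\sigma_y-h\sum_x\sigma_x ,
\end{equation}
with independent $J_{xy}=\pm1$ of equal probability. The symbols $\PP$ and $\EE$ refer to this disorder. For $V\subset\Lambda$, let $\langle\cdots\rangle_V$ be the thermal average of the system restricted to $V$ with a free boundary, and put
\begin{equation}
M_V=\frac12\sum_{x\in V}\sigma_x,\qquad \Phi_V(z)=\langle e^{zM_V}\rangle_{V,\,h=0}.
\end{equation}
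Then $Z(z)=Z(0)\Phi_\Lambda(z)$. Distances are measured in the maximum norm, $B_\rho(x)$ is the box of radius $\rho$ around $x$, and $c,C$ are positive constants that may change from line to line.

Throughout, $T_c=1/\beta_c$ and $m_*$ are the critical temperature and the spontaneous magnetization of the \emph{pure} ferromagnet. Its magnetization $m_\rho$ at the centre of $B_\rho$ with plus boundary spins decreases to $m_*$ as $\rho\to\infty$. We use two known facts about it.
\begin{itemize}
\item[(F1)] For $T>T_c$, $m_\rho$ decays exponentially in $\rho$ \cite{sharp}.
\item[(F2)] For $T<T_c$ and a cube $B$ with free boundary, $|\sum_B\sigma_x|/|B|\to m_*$ in probability as $|B|\to\infty$ \cite{Pisztora}.
\end{itemize}
The amplitude in our results is
\begin{equation}
A=\frac{\pi s_d}{m_*},\qquad \cosh s_d=2^{d-1},\quad s_d>0.
\end{equation}

The Fortuin-Kasteleyn (FK) measure $\phi$ gives a set $\omega$ of open bonds the weight $2^{k(\omega)}\prod_{e\in\omega}v_e$, where $k(\omega)$ counts connected components and $v_e=v=e^{2\beta}-1$. A real field is represented by bonds of weight $e^{|z|}-1$ to a ghost site. Fixed boundary spins are merged with the ghost, or \emph{wired}. The spin glass is described by the measure $\mu$, which is $\phi$ conditioned on having no frustrated open loop \cite{Newman}. The spins are recovered by satisfying all open bonds and orienting at random each component not containing the ghost. We write $\mu_V$ for $\mu$ with all bonds at sites outside $V$ forced to be closed. Paths and clusters use lattice bonds only, unless stated otherwise.

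We use the FKG inequality and the usual monotonicity properties of $\phi$ \cite{Grimmett}, and write $\preceq$ for stochastic domination. In this section $\beta_c\le\beta\le2\beta_c$ and $-1\le z\le1$, and all weights of lattice bonds lie in $[v/2,v]$.

Suppose that some bonds have been revealed. Call a plaquette \emph{fresh} if its bonds are unrevealed, none of its sites is wired, and at most one of its sites touches a revealed open bond. For bonds $e,e'$ of a fresh plaquette and any increasing function $G$, the conditional FK measure satisfies
\begin{equation}
\Cov(\omega_e,\omega_{e'})\ge c,\qquad \Cov(G,\omega_e)\ge c\Cov(G,\omega_{e'}). \label{cov}
\end{equation}
For the first bound, condition on all bonds outside the plaquette. By FKG, the covariance is at least the mean of the conditional covariances, which are non-negative. With probability at least $c$ the three untouched sites have no open bond outside the plaquette. The plaquette is then a free cycle, whose bonds are strictly positively correlated. For the second bound, condition on $\omega_{e'}$. Then FKG gives $\Cov(G,\omega_e)\ge\Cov(G,\omega_{e'})\Cov(\omega_e,\omega_{e'})/{\rm Var}(\omega_{e'})$.

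It follows that a weakening of bonds can be \emph{spread}, as in \cite{AG}. In a wired box, let the weights be $ve^{-\delta}$ on a family of plaquettes that do not touch the boundary. For each $k$ there is $\delta_k>0$ such that this measure is dominated by the following one: the weight is $ve^{-\delta_k}$ on all bonds within distance $k$ of the family and at distance at least $2$ from the boundary, and $v$ elsewhere. Indeed, under linear interpolation of the logarithms of the weights, the derivative of the mean of $G$ is
\[
\delta\sum_{e\ {\rm in\ the\ family}}\Cov(G,\omega_e)-\delta_k\sum_{e\ {\rm near\ the\ family}}\Cov(G,\omega_e).
\]
This is non-negative for small $\delta_k$, by (\ref{cov}) applied along chains of plaquettes.

Now \emph{mark} any family of site-disjoint frustrated plaquettes without wired sites. Let $\bar\phi$ be the FK measure with weights $ve^{-\delta}$ on their bonds.

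\begin{lemma}
There is $\delta>0$, depending only on $d$, with the following properties.

(a) $\mu_V\preceq\bar\phi$ for every $V$.

(b) For $Y\subset V\subset\Lambda$, the measures $\mu_V$ and $\mu_{V\setminus Y}$ can be coupled with a random set $X$, $Y\subset X\subset V$, such that no open lattice bond leaves $X$ in either configuration. Given $X$ and the lattice bonds inside it, both configurations have the law $\mu_{V\setminus X}$ outside. The set $X$ is dominated by the set of sites joined to $Y$ within $V$ under $\bar\phi$.
\end{lemma}

For $\delta=0$ this is the method of Newman \cite{Newman}. Strict comparisons of type (a) are due to Campanino \cite{Campanino} and De Santis \cite{DeSantis}. We give a proof that also yields (b).

\medskip\pf
A \emph{state} is a set $F$ of revealed bonds with values $\bar\xi$. A marked plaquette is \emph{intact} if it has no bond in $F$, and the state is \emph{admissible} if all intact plaquettes are fresh. Let $\phi^F$ be the FK measure, conditioned on $\bar\xi$, in which only the intact plaquettes are weakened.

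Fix an admissible state and a bond $e\notin F$. Let $\nu$ be $\phi^F$ with the weakening removed from the intact plaquette $P$ containing $e$, if there is one. Its conditional measures $\nu_0,\nu_1$ given $\omega_e=0,1$ are the measures of the two successor states. Put $q=\nu(\omega_e=1)-c_0$ if $P$ exists and $q=\nu(\omega_e=1)$ otherwise, where $c_0>0$ is a small constant independent of $\delta$. For increasing $G$ we claim
\begin{equation}
q\,\nu_1(G)+(1-q)\,\nu_0(G)\le\phi^F(G). \label{step}
\end{equation}
Without $P$ this is an equality. Otherwise the left side is $\nu(G)-c_0[\nu_1(G)-\nu_0(G)]$. If $n_P$ counts the open bonds of $P$, then FKG and (\ref{cov}) give
\begin{eqnarray*}
\nu(G)-\phi^F(G)&=&\frac{\Cov_\nu(G,1-e^{-\delta n_P})}{\nu(e^{-\delta n_P})}\le\delta e^{4\delta}\Cov_\nu(G,n_P)\\
&\le& C\delta\,[\nu_1(G)-\nu_0(G)].
\end{eqnarray*}
So (\ref{step}) holds when $C\delta\le c_0$.

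Next we prove, by induction on the number of unrevealed bonds, that for every admissible state and every $\xi\le\bar\xi$ of positive probability
\begin{equation}
\mu_V(\omega_e=1\,|\,\xi)\le q\quad(e\notin F),\qquad \mu_V(\,\cdot\,|\,\xi)\preceq\phi^F. \label{ind}
\end{equation}
Let $\mathcal C$ be the event that the ends of $e$ are connected, possibly through the ghost. Let $\mathcal C^-\subset\mathcal C$ be the event that opening $e$ creates a frustrated loop. With $\mu_0=\mu_V(\,\cdot\,|\,\xi,\omega_e=0)$, a bond $e$ that is not forced to be closed has the odds
\begin{equation}
\frac{\mu_V(\omega_e=1\,|\,\xi)}{\mu_V(\omega_e=0\,|\,\xi)}=\frac{v_e}{2}\left[1+\mu_0(\mathcal C)-2\mu_0(\mathcal C^-)\right]. \label{odds}
\end{equation}
The odds under $\nu$ are $v_e[1+\nu_0(\mathcal C)]/2$. Revealing closed bonds preserves admissibility, so $\mu_0(\mathcal C)\le\nu_0(\mathcal C)$ by induction. This proves the first part of (\ref{ind}) when there is no $P$. When $P$ exists there are three cases.
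\begin{itemize}
\item If $e$ is forced to be closed, the bound is trivial.
\item If another bond $e'$ of $P$ is forced to be closed, use the induction hypothesis with $e$ and $e'$ closed. This gives the bound $\nu(\omega_e=1\,|\,\omega_{e'}=0)$, which is at most $q$ by (\ref{cov}).
\item Otherwise $\mu_0(\mathcal C^-)\ge c$, which suffices. To see this, close all bonds at the three untouched sites of $P$ and then open the three bonds of $P\setminus e$. The result lies in $\mathcal C^-$ and has no frustrated loop. The map has bounded multiplicity and lowers the weight by at most a bounded factor.
\end{itemize}
For the second part of (\ref{ind}), choose $e$ in an intact plaquette if one is left, and arbitrarily otherwise. Both successor states are admissible, so the induction hypothesis, the first part and (\ref{step}) give the claim. The case $F=\emptyset$ is (a).

For (b), start from $X=Y$. If an intact plaquette meets $X$, reveal one of its bonds at a site of $X$. Otherwise reveal any new lattice bond of $V$ touching $X$. This order keeps the state admissible. At each step use one uniform random number to open the bond with probability $q$ in $\bar\xi$, and with the correct conditional probability in each of the two configurations. By (\ref{ind}) both configurations stay below $\bar\xi$. When a bond of $V$ is open in $\bar\xi$, add its ends to $X$. At the end no open bond leaves $X$, so the remainder of each configuration has the law $\mu_{V\setminus X}$. By (\ref{step}), $\phi^F(G)$ is a supermartingale for each increasing $G$, which gives the domination of $X$.
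\epf

\section{Distribution of rare regions}

Fix a maximal family of site-disjoint plaquettes independently of the disorder, and mark its frustrated members. Consider the averaged measure $\EE\bar\phi$ in a wired box at $\beta=\beta_c$, $h=0$. One mark changes the probability of a configuration by a factor at most $e^{4\delta}$. Hence a plaquette of the family remains marked with probability at least $c$ when we condition on all bonds except one. By Holley's criterion \cite{Grimmett}, $\EE\bar\phi$ is dominated by a measure in which the whole family is weakened by a fixed amount. Spreading this weakening gives a pure FK measure above $T_c$, to which (F1) applies.

Divide $\Lambda$ by coordinate hyperplanes into blocks with sides between $\ell$ and $2\ell$. Blocks are adjacent if they touch, and $Q^+$ is the union of a block $Q$ with its neighbours. Call $Q$ \emph{crossed} if an open path joins it to the boundary of $Q^+$, and let $p_Q$ be the probability of this under $\bar\phi$ in the wired box $Q^+$. Given $\epsilon>0$, the preceding paragraph lets us choose $\ell$ such that $\EE p_Q<\epsilon^2$ at $\beta_c$. By continuity this persists at some $\beta_1>\beta_c$ and $z_1>0$. Call $Q$ \emph{bad} if $p_Q>\epsilon$ at $(\beta_1,z_1)$, and \emph{good} otherwise. In the rest of this section $\beta_c<\beta\le\beta_1$.

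Among any $n$ blocks, at least $n/5^d$ have disjoint sets $Q^+$. With $\kappa=\epsilon^{1/5^d}$, therefore, $n$ given blocks are all bad with probability at most $\kappa^n$. Likewise, for $|z|\le z_1$, $n$ given good blocks are all crossed with $\bar\phi$-probability at most $\kappa^n$. There are at most $2^{3^dn}$ connected sets of $n$ blocks through a given block, and we take $\kappa$ so small that it outweighs this count and the similar counts below. A long open path crosses a connected set of blocks, half of which are bad or half of which are good. Hence
\begin{equation}
\EE\,\bar\phi\left(x\leftrightarrow\partial B_t(x)\right)\le Ce^{-ct}\qquad(t<L/2,\ |z|\le z_1). \label{decay}
\end{equation}

Now set $h=0$. Fix $K$, let $\theta$ be small and let $\theta^{-1/d}\le L\le\theta^{-K}$. Put
\[
b=\lceil\log^2\theta\rceil,\qquad \rho=2\lfloor\theta^{-1/(4d)}\rfloor .
\]
We define the \emph{rare region} $R$ as the first, in a fixed order, of the unions of blocks that maximize
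\begin{equation}
\#\{\mbox{bad blocks}\}-\frac18\,\#\{\mbox{blocks}\}-b\,\#\{\mbox{components}\}. \label{score}
\end{equation}
Let $j$ be its number of blocks. Comparison with the empty set shows that $R$ has at least $j/8$ bad blocks and at most $j/b$ components. The number of possible sets $R$ with $j$ blocks is thus at most $(N+1)^{j/b}2^{3^dj}\le2^{(3^d+1)j}$, and each occurs with probability at most $2^j\kappa^{j/8}$. For any given $a>1$ we can therefore choose $\kappa$ such that
\begin{equation}
\sum_{R_0\ {\rm with}\ j\ {\rm blocks}}\PP(R=R_0)^{1-1/a}\le e^{-4j}. \label{cost}
\end{equation}

The maximality of (\ref{score}) gives three bounds, valid for every sample.

(i) The union $X_R$ of the clusters meeting $R$ satisfies $\bar\phi(|X_R|>Cj+t)\le Ce^{-ct}$. Indeed, suppose it meets $n\ge8\cdot3^dj$ blocks outside $R$. Adding them to $R$ creates no new component, so at most $n/8$ of them are bad. At most $n/8$ are adjacent to $R$, and all the others are crossed.

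(ii) The cluster $X_y$ of a site $y$ within $\Lambda\setminus R$ satisfies $\bar\phi(|X_y|>Cb+t)\le Ce^{-ct}$. Indeed, if it meets $n\ge8b$ blocks, then all are crossed and at most $n/8+b\le n/4$ are bad.

(iii) Let the block of $x$ be at block distance $D$ from $R$, with $4\le D\le b$, and let $B'$ consist of the blocks within distance $D-1$ of it. Then $x\leftrightarrow\partial B'$ has probability at most $e^{2-D}$, whatever the bonds outside $B'$. Indeed, the path crosses a connected set of $D-2$ blocks that contains the block of $x$ and has all $Q^+\subset B'$. At most $D$ further blocks join this set to $R$, so at most $D/4$ of its blocks are bad.

We next estimate the moment that the rare region can carry. Let $W$ be the set of sites within block distance $b$ of $R$, and define
\begin{equation}
u_x=\frac1{m_\rho}\max_\tau\left|\langle\sigma_x\rangle^\tau_{B_\rho(x)}\right|,
\end{equation}
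where $\tau$ runs over the boundary spins. Lemma 1(a) gives $u_x\le1$.

\begin{lemma}
There are $\lambda>0$ and $T_1<T_c$ such that, for $T_1<T<T_c$ and sufficiently small $\theta$,
\begin{equation}
\EE\exp\Big(\lambda\sum_{x\in W}u_x\Big)\le2. \label{moment}
\end{equation}
For $d=2$ any $\lambda<\log2$ is allowed, with $T_1$ and the block size depending on $\lambda$.
\end{lemma}

\pf
For $x$ as in (iii), the event $x\leftrightarrow\partial B_\rho(x)$ requires both $x\leftrightarrow\partial B'$ and a path from $B'$ to $\partial B_\rho(x)$. The latter has probability at most $|B'|m_{\rho/2}$, which is at most $2|B'|m_\rho$ for small $\theta$ because $m_*>0$. Thus $u_x\le CD^de^{-D}$, and the sites at block distance $D$ contribute at most $CjD^{2d}e^{-D}$ to the sum. Here $C$ does not depend on $T$. So $\sum_Wu_x\le Cj$, and (\ref{cost}) gives (\ref{moment}) with $\lambda=1/C$.

Let now $d=2$ and $\lambda<\log2$. Choose $a>1$ with $a^2\lambda<\log2$, and choose the blocks so that (\ref{cost}) holds. Let $W_D$ be the set of sites within block distance $D$ of $R$. Fix $D$ such that $\sum_{W\setminus W_D}u_x\le j$, and then a constant $\eta>0$ such that $\eta|W_D|\le j$ always.

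Divide the lattice also into rectangular cells with sides between $k$ and $2k$. Let $S$ be the union of the cells containing no frustrated plaquette. Cells belong to $S$ independently, a cell of $k_1\times k_2$ sites with probability $2^{-(k_1-1)(k_2-1)}$. We fix $k$ so large that every cell $I$ satisfies
\begin{equation}
\PP(I\subset S)\,e^{a^2\lambda|I|}\le\eta. \label{cell}
\end{equation}

To bound $u_x$, apply Lemma 1(a) in $B_\rho(x)$, this time marking a maximal site-disjoint family of frustrated plaquettes, and spread the weakening. All bonds at sites outside $S$ are then weakened, except near the boundary. Whatever has been revealed, the odds of such a bond are lower by a fixed factor than in the pure system. Revealing the bonds one by one, we see that the weakened measure is dominated by the pure one in which each of these bonds is deleted independently with a probability $\epsilon_k>0$.

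Condition the pure wired measure on $0\leftrightarrow\partial B_\rho(0)$, an event of probability $m_\rho$. Let $n_p$ be the number of bonds in $B_{\rho_0}(0)$ that are \emph{pivotal}, meaning that closing one destroys the connection. Let $\varpi$ be the law of the lower left end of a uniformly chosen one of them, taken to be $0$ if $n_p=0$. The connection survives only if no pivotal bond is deleted. After translation to $x$, the probability that at least a fraction $1/a$ of these ends lie in $S$ is at most $a\sum_{y\in S}\varpi(y-x)$. Otherwise the connection survives with probability at most $(1-\epsilon_k)^{(1-1/a)n_p}$. By Lemma 3 in the Appendix, the mean of the last quantity is at most $\eta$ if $\rho_0$ is large and $T$ is close to $T_c$. Hence
\begin{equation}
u_x\le\eta+a\sum_{y\in S}\varpi(y-x).
\end{equation}

Fix a possible value $R_0$ of $R$, and put $w_I=\sum_{y\in I}\sum_{x\in W_D}\varpi(y-x)$ for the corresponding $W_D$. Then $w_I\le|I|$ and $\sum_Iw_I=|W_D|$. On the event $R=R_0$ we have $\lambda\sum_Wu_x\le2j+a\lambda\sum_{I\subset S}w_I$. By convexity and (\ref{cell}),
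\[
\EE\exp\Big(a^2\lambda\sum_{I\subset S}w_I\Big)\le\prod_I\Big(1+\eta\frac{w_I}{|I|}\Big)\le e^{j}.
\]
H\"older's inequality and (\ref{cost}) now bound the left side of (\ref{moment}) by $\sum_{j\ge0}e^{3j-4j}<2$.
\epf

\section{Approach of zeros to the origin}

Let $\theta_e$ be the smallest $\theta>0$ with $Z(i\theta)=0$, called the edge in \cite{MNH}. Let $r_{\rm off}$ be the smallest modulus of a zero off the imaginary axis, and $r=\min(\theta_e,r_{\rm off})$. A minimum over the empty set is infinite.

\begin{theorem}
Let $d\ge2$ and $0<T<T_c$. There is $C$ such that, as $\theta\to0$ and uniformly in $N\ge C/\theta$,
\begin{equation}
\PP(\theta_e\le\theta)\ge\exp\left[-\frac{A+o(1)}{\theta}\right]. \label{lower}
\end{equation}
\end{theorem}

\pf
Put $t=\tanh s_d$, fix $0<\eta<1$, and take a cube $B$ with $n\sim(1+\eta)\pi/(tm_*\theta)$ sites. Suppose that $J_{xy}=\tau_x\tau_y$ inside $B$ for some signs $\tau_x$. In the isolated cube, $2M_B$ is then distributed as $\sum\tau_x\sigma_x$ in the pure ferromagnet.

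If the $\tau_x$ are drawn independently with mean $t$, then $\sum(\tau_x-t)\sigma_x$ has mean square at most $n$. By (F2), $|M_B|/n\to tm_*/2$ in thermal probability for a set of $\tau$ of probability tending to one. For these $\tau$,
\[
\Phi_B(i\theta)=\langle\cos\theta M_B\rangle_B\to\cos\frac{(1+\eta)\pi}{2}<0,
\]
so $\Phi_B(i\theta')=0$ for some $0<\theta'<\theta$. The entropy of one $\tau_x$ is $\log(2\cosh s_d)-s_dt=d\log2-s_dt$. We have therefore found at least $2^{dn}e^{-s_dtn-o(n)}$ bond patterns in $B$ with such a zero.

Fix one of these patterns and any bonds outside $B$. Average $Z(i\theta')$ over the signs of the $o(n)$ bonds joining $B$ to the outside. Each factor $e^{\beta J_{xy}\sigma_x\sigma_y}$ becomes $\cosh\beta$, so the average is proportional to $\Phi_B(i\theta')$ and vanishes. By spin-flip symmetry $Z$ is real on the imaginary axis. Hence $Z(i\theta')\le0$ for at least one choice of these signs, and for this choice $\theta_e\le\theta'$ because $Z(0)>0$.

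We have prescribed $dn+o(n)$ bonds, so the total probability is at least $e^{-s_dtn-o(n)}$. Since $s_dtn\sim(1+\eta)A/\theta$ and $\eta$ is arbitrary, (\ref{lower}) follows.
\epf

The proof applies equally to the cylindrical boundary conditions of \cite{MNH}, and it includes their temperature $T=0.5$. It excludes a tail $\exp(-c/\theta^\Delta)$ with $\Delta>1$ and $c$ independent of $L$, even with a prefactor polynomial in $L$.

A simple bound suggests why small systems give $\Delta\approx2$. If $\theta_e\le\theta$, then $\langle\cos\theta_eM_\Lambda\rangle=0$, so $|M_\Lambda|\ge\pi/(3\theta)$ has thermal probability at least $1/3$. By gauge symmetry the spins are independent after averaging over the disorder. The inequalities of Markov and Hoeffding give, at any temperature,
\begin{equation}
\PP(\theta_e\le\theta)\le6\exp\left[-\frac{2\pi^2}{9N\theta^2}\right].
\end{equation}
At fixed size this has the form $\Delta=2$, but its amplitude vanishes as $1/N$. The next theorem gives an amplitude that does not depend on the size.

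\begin{theorem}
Let $d\ge2$. There are $0<\alpha<1$ and $T_1<T_c$ such that the following holds for $T_1<T<T_c$ and every $K$. For sufficiently small $\theta$ and all $L\le\theta^{-K}$,
\begin{equation}
\PP(r\le\theta)\le e^{-\alpha A/\theta},\qquad \PP(r_{\rm off}\le\theta)\le e^{-2\alpha A/\theta}. \label{upper}
\end{equation}
For $d=2$ any $\alpha<1$ is allowed, with $T_1$ depending on $\alpha$.
\end{theorem}

\pf
If $N<1/\theta$, then $\Phi_\Lambda(z)=\langle\cosh zM_\Lambda\rangle$ has positive real part for $|z|\le\theta$. We may therefore assume $L\ge\theta^{-1/d}$ and use section 3. Choose $0<s<s_d$ such that Lemma 2 holds with $\lambda=\log\cosh s$, and let $\alpha<s/s_d$. For $d=2$ every $s<s_2$ is allowed. By (\ref{cost}) we have $j\le A/\theta$ except with probability $2e^{-4A/\theta}$. The first two steps concern samples with $j\le A/\theta$, and constants may now depend on $T$.

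\textit{Removal of the background.} We show by induction on $|V|$ that, for $y\in V\subset\Lambda\setminus R$ and complex $|z|\le2\theta$,
\begin{equation}
\Phi_V(z)\ne0,\qquad \left|\Phi_V(z)/\Phi_{V\setminus y}(z)-1\right|\le\theta^{3/2}. \label{ratio}
\end{equation}
Inductions on such ratios are familiar from \cite{DS}. Lemma 1(b) at zero field with $Y=\{y\}$ gives
\[
\Phi_V-\Phi_{V\setminus y}=\langle(H-H')\,\Phi_{V\setminus X}\rangle ,
\]
where the average is over the coupling. Here $H$ and $H'$ are the means of $e^{zM_X}$ and $e^{zM_{X\setminus y}}$ over the orientations of the clusters in the two configurations. By spin-flip symmetry each differs from $1$ by at most $\cosh(\theta|X|)-1$. The induction hypothesis gives $|\Phi_{V\setminus X}/\Phi_{V\setminus y}|\le e^{\theta|X|}$. By (ii), the deviation in (\ref{ratio}) is at most $\langle\theta^2|X|^2e^{2\theta|X|}\rangle\le C\theta^2b^2\le\theta^{3/2}$, as required.

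Now let $X=X_R$ under $\mu_\Lambda$. Then $\Phi_\Lambda(z)=\langle e^{zM_X}\Phi_{\Lambda\setminus X}(z)\rangle$, and $\langle e^{3\theta|X|}\rangle\le C$ by (i). With (\ref{ratio}) we obtain, uniformly in the samples and in $|\zeta|\le2$,
\begin{equation}
\Psi(\zeta)\equiv\frac{\Phi_\Lambda(\theta\zeta)}{\Phi_{\Lambda\setminus R}(\theta\zeta)}=\langle e^{\zeta\theta M_X}\rangle+o(1),\qquad|\Psi(\zeta)|\le C. \label{Psi}
\end{equation}
In this disc $\Psi$ is analytic and has the same zeros as $Z(\theta\zeta)$.

\textit{Removal of thermal noise.} Let $\Gamma$ be a grid of coordinate hyperplanes with spacings between $\rho^2$ and $2\rho^2$. Let $W'$ be the set of sites of $W$ farther than $\rho$ from $\Gamma$. By averaging over translations we can choose $\Gamma$, as a function of $W$ only, such that $|W\setminus W'|\le C|W|/\rho$. Let $\tilde M$ be the conditional mean of $M_{W'}$ given the spins on $\Gamma$. Then
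\begin{equation}
\theta(M_X-\tilde M)\to0\quad\mbox{in thermal probability,} \label{noise}
\end{equation}
uniformly in the samples. This follows from $|W|\le Cb^d/\theta$ and four estimates.
\begin{itemize}
\item By (iii), $X\subset W$ except with probability $Ne^{2-b}=o(1)$.
\item By (ii), $\langle M_{W\setminus X}^2\rangle\le Cb|W|=o(\theta^{-2})$.
\item $|M_{W\setminus W'}|\le C|W|/\rho=o(\theta^{-1})$.
\item The boxes of the grid are independent given the spins on $\Gamma$, so $\langle(M_{W'}-\tilde M)^2\rangle\le C\rho^{2d}|W|=o(\theta^{-2})$.
\end{itemize}

\textit{Size of the moment.} The objects $R$, $\Gamma$, $W'$ and $u_x$ are invariant under the gauge transformation $J_{xy}\to\tau_xJ_{xy}\tau_y$. It turns $2\tilde M$ into $\sum_{W'}\tau_x\langle\sigma_x\,|\,\sigma_\Gamma\rangle$, and $|\langle\sigma_x\,|\,\sigma_\Gamma\rangle|\le m_\rho u_x$ on $W'$. Averaging over uniform $\tau$ and using $\log\cosh su\le u\log\cosh s$ for $0\le u\le1$, we get from Lemma 2
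\[
\EE\langle e^{2s\tilde M/m_\rho}\rangle\le\EE\prod_{x\in W}\cosh su_x\le2 .
\]
Thus, for any $y>0$, the event $|\tilde M|>y/\theta$ has thermal probability at most $\theta$, except on a set of samples of probability at most
\begin{equation}
4\theta^{-1}\exp\left[-\frac{2sy}{m_\rho\theta}\right]. \label{exc}
\end{equation}

\textit{Location of the zeros.} Fix $y$ and take any sequence of non-exceptional samples with $\theta\to0$. By (\ref{Psi}) and (\ref{noise}), along a subsequence $\Psi$ converges uniformly on $|\zeta|\le2$ to $\langle\cosh\zeta U\rangle$, where $U$ is a symmetric random variable with $|U|\le y$. Write $\zeta=\zeta_1+i\zeta_2$ and let $|\zeta|\le1$.

If $y<\pi/2$, the real part $\langle\cosh\zeta_1U\cos\zeta_2U\rangle$ is positive. Hence $r>\theta$ for all non-exceptional samples once $\theta$ is small.

Now let $y<\pi$. If $U\equiv0$ the limit has no zeros. Otherwise its imaginary part $\langle\sinh\zeta_1U\sin\zeta_2U\rangle$ is non-zero whenever $\zeta_1\zeta_2\ne0$, and it is positive on the real axis. All its zeros with $|\zeta|\le1$ are therefore imaginary. They are simple, since $\langle U\sin\zeta_2U\rangle\ne0$. By Hurwitz's theorem exactly one zero of $\Psi$ lies near each of them. The zeros of $Z$ are symmetric under $z\to-\bar z$, so this zero is itself imaginary. Hence $r_{\rm off}>\theta$ for all non-exceptional samples once $\theta$ is small.

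Taking $y$ close to $\pi/2$ and to $\pi$ in (\ref{exc}) gives (\ref{upper}).
\epf

Theorems 1 and 2 show that $\Delta=1$ in the interval $T_1<T<T_c$. In two dimensions they also show that the amplitude $A=\pi\log(2+\sqrt3)/m_*$ is asymptotically exact as $T\to T_c$.

\section{Singularity of the free energy}

We now pass to the infinite system and consider, for real $z$ and $z'$,
\begin{equation}
f(z)=\lim_{L\to\infty}\frac{\EE\log Z(z)}{N},\qquad
g(z,z')=\lim_{L\to\infty}\frac{\Cov\left(\langle M_\Lambda\rangle_z,\langle M_\Lambda\rangle_{z'}\right)}{N}.
\end{equation}
Here the covariance is over the disorder, and $-Tf$ is the quenched free energy per spin.

\begin{theorem}
Let $d\ge2$, let $\alpha$ and $T_1$ be as in Theorem 2, and let $T_1<T<T_c$.

(a) The functions $f$ and $g$ are infinitely differentiable near the origin.

(b) Let $d=2$ and choose $\alpha>1/2$. Then the Taylor coefficients $a_{2n}=f^{(2n)}(0)/(2n)!$ satisfy, as $n\to\infty$,
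\begin{equation}
\frac{(2n)!}{(A+o(1))^{2n}}\le(-1)^{n+1}a_{2n}\le\frac{(2n)!}{(\alpha A-o(1))^{2n}}. \label{main}
\end{equation}
In particular the free energy is not analytic at $h=0$.

(c) For every $d\ge2$ the function $g$ is not analytic at $(0,0)$.
\end{theorem}

\pf
(a) Let $|z|\le z_1$, and let $V$ contain the $t$-neighbourhood of the sites $x_1,\dots,x_n$. Apply Lemma 1(b) to $\Lambda$ with $Y=\Lambda\setminus V$, together with (\ref{decay}). The means of any product of these spins in $\Lambda$ and in $V$ then differ by at most $Cne^{-ct}$ in disorder average. The cumulant $\langle\sigma_{x_1};\dots;\sigma_{x_n}\rangle$ is a polynomial of degree $n$ in such means, with coefficients of total modulus at most $n^n$. It therefore changes by at most $Cn^{n+2}e^{-ct}$ on average.

If the sites have diameter $D\ge4n$, their $D/(4n)$-neighbourhood is disconnected and the cumulant vanishes in it. So its mean modulus in $\Lambda$ is at most $Cn^{n+2}e^{-cD/n}$. If $D\le L/8$, we can instead take $V=B_{L/4}(x_1)$, which is the same in every larger lattice. The $n$th derivative of $f_L=N^{-1}\EE\log Z$ is $2^{-n}$ times the sum of the averaged cumulants with $x_1=0$. Thus for $L'\ge L\ge32n$ and $n\ge1$,
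\begin{equation}
\left|f_L^{(n)}(z)-f_{L'}^{(n)}(z)\right|\le(Cn)^{Cn}\sum_{D\ge L/8}(2D+1)^{dn}e^{-cD/n}. \label{conv}
\end{equation}

The same bound holds for the derivatives of the finite-volume version of $g$, with $n$ the total number of spins in the two cumulants. Indeed, if the neighbourhood of all $n$ sites is disconnected, then in it either one cumulant vanishes or the two are independent. So all derivatives converge uniformly, which proves (a). Note also that the right side of (\ref{conv}) tends to zero when $n\to\infty$ with $L\ge n^3$.

(b) Let $c_{2n}$ be the coefficient of $z^{2n}$ in $\log Z(z)$. The even function $Z$ is $e^{-Nz/2}$ times a polynomial of degree $N$ in $e^z$, so it has $N$ zeros $z_i$ in each period strip. Its product representation gives
\begin{equation}
(-1)^{n+1}c_{2n}=\frac1{2n}\sum_i(iz_i)^{-2n}. \label{sum}
\end{equation}
Every imaginary zero contributes a positive term. For any $t>0$, the terms of the sum with $|z_i|\ge t$ have total modulus at most $N(t^{-2n}+C)$. Hence
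\begin{equation}
\theta_e^{-2n}-N(r_{\rm off}^{-2n}+C)\le2n(-1)^{n+1}c_{2n}\le N(r^{-2n}+C). \label{sandwich}
\end{equation}

Take $L=(2n)^3$, so that $a_{2n}=N^{-1}\EE c_{2n}+o(1)$ by (\ref{conv}). Theorem 1 with $\theta=A/(2n)$ and Stirling's formula give
\[
\EE\,\theta_e^{-2n}\ge(2n)!\,A^{-2n}e^{-o(n)}.
\]
For large $n$, Theorem 2 with $K=7$ applies to every $\theta\le n^{-1/2}$. Integrating the tails gives
\[
\EE\,r^{-2n}\le n^n+\frac{(2n)!}{(\alpha A)^{2n}},\qquad
\EE\,r_{\rm off}^{-2n}\le n^n+\frac{(2n)!}{(2\alpha A)^{2n}}.
\]
Since $2\alpha>1$ and $N$ is polynomial in $n$, the zeros off the axis are negligible in the average of (\ref{sandwich}). This proves (\ref{main}), so the Taylor series has zero radius of convergence.

(c) Take $\theta=1/n$ and $L=(5n)^3$ with $n$ large. By Theorem 1 and (\ref{cost}), with probability at least $e^{-2An}$ we have both $\theta_e\le\theta$ and $j\le A/\theta$. For these samples (\ref{Psi}) and Jensen's formula bound the number $k$ of zeros in $|z|\le3\theta/2$ by a constant.

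Tur\'an's second main theorem \cite{Turan} states that for any complex $w_1,\dots,w_k$ there is an integer $p$ with $n<p\le n+k$ and
\[
\Big|\sum_iw_i^p\Big|\ge\left[\frac{k}{8e(n+k)}\right]^k\max_i|w_i|^p.
\]
Apply this to $w_i=z_i^{-2}$. The remaining zeros contribute at most $N[(2n/3)^{2p}+C]$ to the sum in (\ref{sum}), so $|c_{2p}|\ge n^{2p-C}$.

On the other hand, by Theorem 2 at least half of all samples have no zero in $|z|\le3\theta/2$. For them $|c_{2p}|\le N[(2n/3)^{2p}+C]$, which is exponentially smaller. Therefore ${\rm Var}(c_{2p})\ge e^{-Cn}n^{4p}$ for one of the boundedly many values of $p$. By (\ref{conv}), the Taylor coefficient of $(zz')^{2p-1}$ in $g$ is $4p^2N^{-1}{\rm Var}(c_{2p})+o(1)$. These coefficients grow faster than any exponential, so $g$ is not analytic.
\epf

For $T>T_c$ the unweakened FK clusters already have exponential tails, by (F1) and the block argument. The induction (\ref{ratio}) then works with $\delta=0$, $R=\emptyset$ and a fixed small $\theta$ for all $L$, so $f$ is analytic at the origin. In two dimensions the singularity therefore sets in precisely at the critical temperature of the pure system.

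\section{Conclusion}

We have proved that the undiluted symmetric $\pm J$ model has an equilibrium Griffiths singularity in an interval of paramagnetic temperatures below $T_c$. In two dimensions the free energy is smooth but not analytic at zero field, and its Taylor coefficients at high order are dominated by the zeros on the imaginary axis. In every dimension $d\ge2$ the covariance of the magnetization is non-analytic, and the distribution of the edge has the exponent $\Delta=1$, as in the diluted ferromagnet.

The exclusion of $\Delta>1$ holds at all $T<T_c$. Theorems 2 and 3 are restricted to $T_1<T<T_c$, and we have no numerical value for $T_1$. In particular they do not reach the temperature $T=0.5$ of \cite{MNH}. The non-analyticity of the mean free energy for $d\ge3$ also remains open. Planarity is essential only for Lemma 3, which concerns the pure ferromagnet.

\appendix
\section{Pivotal bonds of the pure system}

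Let $d=2$ and $h=0$, write $B_n=B_n(0)$, and let $\mathcal E$ be the event $0\leftrightarrow\partial B_\rho$ under the pure wired FK measure on $B_\rho$.

\begin{lemma}
For all $n_0$ and $\eta>0$ there are $\rho_0$ and $\beta_2>\beta_c$ with the following property. For $\beta_c\le\beta\le\beta_2$ and $\rho>\rho_0$, the conditional probability given $\mathcal E$ that $B_{\rho_0}$ contains at least $n_0$ pivotal bonds is at least $1-\eta$.
\end{lemma}

We use Theorem 1.1 of Chelkak, Duminil-Copin and Hongler \cite{CDH}. At $\beta_c$, suppose that two boundary arcs of a simply connected lattice domain have effective resistance at most $C$ between them. Then an open path in the domain joins them with probability at least $c(C)>0$, for any boundary condition. By self-duality the same holds for dual paths, which cross closed bonds only. The resistance is bounded whenever the arcs are joined by $cn$ disjoint lattice paths of length at most $Cn$.

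\medskip\pf
Let $\mathcal D_n$ be the event that some circuit of the dual lattice in $B_{9n}\setminus B_n$ surrounds the origin and crosses at most one open bond. On $\mathcal E\cap\mathcal D_n$ this annulus contains a pivotal bond. We show that at $\beta_c$, for large $n$ and any configuration $\xi$ outside the annulus that is compatible with $\mathcal E$,
\begin{equation}
\phi(\mathcal D_n\,|\,\mathcal E,\xi)\ge c. \label{piv}
\end{equation}
This suffices. For a given $n$ only finitely many different conditional measures occur, so the bound persists with $c/2$ near $\beta_c$ in any fixed finite collection of disjoint annuli. The number of pivotal bonds then dominates a binomial variable with as many trials as we wish.

To prove (\ref{piv}), condition on $\xi$. Let $O_1$ be the innermost open circuit around the origin in $B_{2n}\setminus B_n$, and $O_2$ the outermost one in $B_{8n}\setminus B_{7n}$. Let $\mathcal E'$ be the event that both exist, $0\leftrightarrow O_1$ and $O_2\leftrightarrow\partial B_\rho$. FKG and the crossing bounds give $\phi(\mathcal E'\,|\,\xi)\ge c\,\phi(\mathcal E\,|\,\xi)$. We can reveal the circuits and decide $\mathcal E'$ without looking between them. It remains to produce both $O_1\leftrightarrow O_2$ and $\mathcal D_n$ with conditional probability at least $c$. We do so in three steps, each of probability at least $c$.

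First, require horizontal dual crossings of $[3n,6n]\times[-2n,-n]$ and $[3n,6n]\times[n,2n]$. Require also a dual path joining the two ends of the horseshoe obtained by removing $[3n,6n]\times(-n,n)$ from $B_{6n}\setminus B_{3n}$. These events are decreasing, so FKG applies. Let $\psi_-$ be the lowest crossing of the lower rectangle and $\psi_+$ the highest crossing of the upper one. Let $\Omega$ be the part of the strip $3n\le x_1\le6n$ between them. Reveal $\psi_\pm$ and the bonds of $B_{6n}\setminus B_{3n}$ outside $\Omega$. We retain only the information that $\psi_+$ and $\psi_-$ exist and are joined outside $\Omega$ by a dual path going around the origin, which is decided by the revealed bonds.

Second, an open horizontal crossing of $[3n,6n]\times[-n/2,0]$ has probability at least $c$. So with at least this probability $\Omega$ has a lowest open horizontal crossing $\gamma$, lying in $x_2\le0$. Reveal $\gamma$ and the bonds below it. Since $\gamma$ is lowest, the face on the lower side of each of its bonds is joined to $\psi_-$ by a dual path.

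Third, the vertical segments through $(4n,n/2)$ and $(5n,n/2)$ cut the unrevealed part of $\Omega$ into three pieces. We require:
\begin{itemize}
\item a dual path in the middle piece from $\psi_+$ to a face bordering a bond $e$ of $\gamma$;
\item an open path from $\gamma$ to $O_1$, through the left piece and the corridor $n/4\le x_2\le3n/4$ leading from it to $O_1$;
\item an open path from $\gamma$ to $O_2$, through the right piece and the corresponding corridor.
\end{itemize}
The three domains are disjoint. In each, the target arcs are joined by $cn$ disjoint lattice paths of length at most $Cn$, vertical in the middle piece and L-shaped in the other two. Since the crossing bound holds for any boundary condition, it can be applied to the domains in turn.

Now $O_1$ and $O_2$ are connected through $\gamma$. The dual paths on the two sides of $e$, together with $\psi_\pm$ and the path joining them, surround the origin and cross no open bond other than $e$. This proves (\ref{piv}).
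\epf

\section*{References}
\begin{thebibliography}{99}
\bibitem{LY} Lee T D and Yang C N 1952 \textit{Phys. Rev.} \textbf{87} 410
\bibitem{Ozeki} Ozeki Y and Nishimori H 1988 \textit{J. Phys. Soc. Japan} \textbf{57} 1087
\bibitem{MNH} Matsuda Y, Nishimori H and Hukushima K 2008 \textit{J. Phys. A: Math. Theor.} \textbf{41} 324012 (arXiv:0712.4063)
\bibitem{Griffiths} Griffiths R B 1969 \textit{Phys. Rev. Lett.} \textbf{23} 17
\bibitem{Bray} Bray A J and Huifang D 1989 \textit{Phys. Rev.} B \textbf{40} 6980
\bibitem{Randeria} Randeria M, Sethna J P and Palmer R G 1985 \textit{Phys. Rev. Lett.} \textbf{54} 1321
\bibitem{Dhar} Dhar D, Randeria M and Sethna J P 1988 \textit{Europhys. Lett.} \textbf{5} 485
\bibitem{DKP} von Dreifus H, Klein A and Perez J F 1995 \textit{Commun. Math. Phys.} \textbf{170} 21
\bibitem{Campanino} Campanino M 1998 Strict inequality for critical percolation values in frustrated random cluster models \textit{Markov Process. Related Fields} \textbf{4} 395
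\bibitem{DeSantis} De Santis E 2001 \textit{Electron. J. Probab.} \textbf{6} paper 6
\bibitem{Bethe} Matsuda Y, M\"uller M, Nishimori H, Obuchi T and Scardicchio A 2010 \textit{J. Phys. A: Math. Theor.} \textbf{43} 285002 (arXiv:1001.4873)
\bibitem{sharp} Aizenman M, Barsky D J and Fern\'andez R 1987 \textit{J. Stat. Phys.} \textbf{47} 343; Duminil-Copin H and Tassion V 2016 \textit{Commun. Math. Phys.} \textbf{343} 725
\bibitem{Pisztora} Pisztora A 1996 \textit{Probab. Theory Related Fields} \textbf{104} 427; Bodineau T 2005 \textit{ibid.} \textbf{132} 83; Bodineau T 2006 \textit{ibid.} \textbf{135} 153; for $d=2$, Couronn\'e O and Messikh R J 2004 \textit{Stochastic Process. Appl.} \textbf{113} 81
\bibitem{Newman} Newman C M 1997 \textit{Topics in Disordered Systems} (Basel: Birkh\"auser)
\bibitem{Grimmett} Grimmett G 2006 \textit{The Random-Cluster Model} (Berlin: Springer)
\bibitem{AG} Aizenman M and Grimmett G 1991 \textit{J. Stat. Phys.} \textbf{63} 817; Bezuidenhout C E, Grimmett G R and Kesten H 1993 \textit{Commun. Math. Phys.} \textbf{158} 1
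\bibitem{DS} Dobrushin R L and Shlosman S B 1987 \textit{J. Stat. Phys.} \textbf{46} 983
\bibitem{Turan} Tur\'an P 1984 \textit{On a New Method of Analysis and its Applications} (New York: Wiley)
\bibitem{CDH} Chelkak D, Duminil-Copin H and Hongler C 2016 \textit{Electron. J. Probab.} \textbf{21} paper 5 (arXiv:1312.7785)
\end{thebibliography}

\end{document}
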